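\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{constr}[thm]{Construction}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\Lau}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\title{$R$-equivalence on cubic surfaces over function fields of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all rational points of a cubic hypersurface of dimension at least $2$ are $R$-equivalent when the ground field is the function field of a curve over an algebraically closed field $k$, or the field $k\Lau{t}$. No restriction is placed on the characteristic or on the singularities. The main step is geometric: in characteristic $0$, a smooth cubic surface is dominated by the product of its fourth symmetric power and a line, with rationally connected generic fiber.
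\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective scheme over a field $K$. Following Manin \cite{Manin}, \emph{$R$-equivalence} is the smallest equivalence relation on $X(K)$ that identifies $f(0)$ and $f(\infty)$ for every morphism $f:\PP^1_K\to X$. We denote the quotient by $X(K)/R$.

If $K$ is the function field of a complex curve, then every smooth projective rationally connected variety over $K$ has a rational point, by Graber, Harris and Starr \cite{GHS}. Colliot-Th\'el\`ene has asked whether such a variety has only one $R$-equivalence class \cite[Section 10]{CTsurvey}.

The answer is known to be positive for conic bundles of degree $4$ \cite{CTSk}, for del Pezzo surfaces of degree $4$ (Colliot-Th\'el\`ene, see \cite{Tian}; a much stronger result is in \cite{TZ}), for cubic hypersurfaces in $\PP^n$ with $n\geq 5$ \cite{Madore}, and for complete intersections of low degree \cite{Pirutka}. For cubic surfaces, Tian \cite{Tian} treated the local field $\CC\Lau{t}$, assuming that the surface has GIT stable reduction after a base change. The analogous question for zero-cycles on geometrically rational surfaces was settled in \cite{CT83}. However, over general fields $R$-equivalence on such surfaces can be strictly finer than rational equivalence \cite{STZ}. To our knowledge, the cases of cubic surfaces and cubic threefolds have remained open, already for $K=\CC(t)$.

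We answer the question for all cubics.

\begin{thm}\label{thm:main}
Let $k$ be an algebraically closed field of any characteristic. Let $K$ be the function field of a curve over $k$, or the field $k\Lau{t}$. Then every cubic hypersurface $X\subset\PP^n_K$ with $n\geq3$, smooth or not, has exactly one $R$-equivalence class.
\end{thm}

We call a variety in characteristic $0$ \emph{rationally connected} if it is geometrically integral and its smooth projective models are geometrically rationally connected. We say that a field $K$ of characteristic $0$ has \emph{property} (RC) if every smooth projective rationally connected variety over $K$ has a $K$-point. Theorem \ref{thm:main} is obtained by specialization from the next statement.

\begin{thm}\label{thm:rc}
Over a field with property \textup{(RC)}, every smooth cubic hypersurface of dimension at least $2$ has exactly one $R$-equivalence class.
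\end{thm}

The heart of the paper is the following result, which needs no arithmetic hypothesis.

\begin{thm}\label{thm:fibers}
Let $X$ be a smooth cubic surface over a field $K$ of characteristic $0$. There is a dominant rational map
\[
\Phi:\Sym^4X\times\PP^1\dashrightarrow X,
\]
defined over $K$, whose generic fiber is rationally connected.
\end{thm}

Over an arbitrary field we obtain a weak form of rational simple connectedness.

\begin{cor}\label{cor:rsc}
Let $X$ be a smooth cubic hypersurface of dimension at least $2$ over a field $K$ of characteristic $0$, and let $x,y\in X(K)$. There is a rationally connected $K$-variety $W$ such that $x$ and $y$ are $R$-equivalent over $K(W)$.
\end{cor}

As in \cite{Tian}, the plan is to dominate $X$ by a variety with a single $R$-equivalence class, in such a way that the fibers have rational points. On $\Sym^4X$, $R$-equivalence agrees with rational equivalence. We check this in Section \ref{sec:cycles} by the method of Coray \cite{Coray} and Colliot-Th\'el\`ene \cite{CTzero}; see also \cite{Porzio}.

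The map $\Phi$ comes from the net of quadrics with which Alexeev and Schreieder \cite[Section 4]{AS} pass from a point of degree $4$ to a rational point. We rewrite it in terms of rank $2$ bundles, a tool used for zero-cycles on cubic surfaces by Voisin \cite{Voisin}. What is new is the study of its fibers. A fiber is birational to a sevenfold in $\PP^{11}$ that contains a plane. After a finite cover, the normal cone along this plane becomes, up to codimension $2$, a vector bundle of rank $5$ on a K3 surface. We show that all quotients of this bundle have positive degree, and deduce rational connectedness. For criteria of this general kind, compare \cite{Peternell}.

We know little about the arithmetic of these sevenfolds beyond their rational connectedness. For this reason we do not reach arbitrary $C_1$ fields, and we do not settle the finiteness of $X(K)/R$ over number fields.

Throughout, $H$ is the hyperplane class of a cubic surface $X$, so that $K_X=-H$.

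\section{$R$-equivalence and zero-cycles of degree $4$}\label{sec:cycles}

In this section $K$ has characteristic $0$. A birational morphism of smooth projective $K$-varieties induces a bijection on $R$-equivalence classes \cite[Proposition 10]{CTS}. For a smooth variety $Y$ we may therefore put $r(Y)=Y^c(K)/R$, where $Y^c$ is any smooth projective compactification.

By choosing compactifications to which the maps extend, one sees that $r$ is a functor on smooth varieties, and that a morphism from $Y$ to a projective variety $Y'$ induces a map $r(Y)\to Y'(K)/R$, compatibly with composition. A dominant morphism of smooth varieties that gives a purely transcendental extension of function fields induces a bijection on $r$.

\begin{lem}\label{lem:HC}
For a smooth projective surface $X$, the Hilbert--Chow morphism induces a bijection $(\Hilb^nX)(K)/R\to(\Sym^nX)(K)/R$.
\end{lem}

\begin{proof}
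Over any extension of $K$, every effective zero-cycle is the cycle of a subscheme. Hence $K$-points and $K(t)$-points of $\Sym^nX$ lift, and so do morphisms from $\PP^1_K$. It remains to connect two subschemes with the same cycle.

We may work at one closed point, with completed local ring $F[[u,v]]$. A one-parameter subgroup of the diagonal torus connects any ideal of colength $m$ to a monomial ideal. One can pass between any two monomial ideals of colength $m$ by moving one box of the Young diagram at a time. If $I$ and $I'$ differ by one such move, then $(I+I')/(I\cap I')$ has dimension $2$ and is killed by the maximal ideal. Its one-dimensional subspaces give a $\PP^1$ of ideals joining $I$ to $I'$.
\end{proof}

\begin{prop}\label{prop:sym4}
Let $X$ be a smooth cubic surface with $X(K)\neq\emptyset$. Two rationally equivalent effective zero-cycles of degree $4$ on $X$ are $R$-equivalent as points of $\Sym^4X$.
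\end{prop}

\begin{proof}
The surface is unirational \cite{KollarCubic}, so there are $o_1,o_2\in X(K)$ whose blow-up $X'$ is a del Pezzo surface of degree $1$. Fix a third point $o\in X(K)$, and put $A_n=(\Sym^nX)(K)/R$. We claim that adding $o$ gives a bijection $A_n\to A_{n+1}$ for each $n\geq4$.

First we find a linear system $\Lambda$ of dimension at least $n+1$, on $X$ or on $X'$, whose members pass through $o$ and whose general member is smooth and geometrically irreducible of genus at most $n$. Put $g_d=1+3d(d-1)/2$. This is the genus of $dH$, and $h^0(dH)=g_{d+1}$.
\begin{itemize}
\item If $g_d\leq n\leq g_{d+1}-3$ with $d\geq2$, take the members of $|dH|$ through $o$.
\item If $n=g_d-2$ or $n=g_d-1$ with $d\geq3$, take the members of $|(d-2)H-2K_{X'}|$ through $o$. They come from curves in $|dH|$ with double points at $o_1$ and $o_2$. The genus is $g_d-2$ and the dimension is at least $g_{d+1}-8>g_d$. Bertini's theorem applies because $|-2K_{X'}|$ is base point free.
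\end{itemize}
Since $g_2=4$, this covers every $n\geq4$.

Let $\mc C\to U\subset\Lambda$ be the family of smooth members. For $m=n,n+1$, let $S_m$ be its $m$-th relative symmetric power. The map $S_m\to\Sym^mX$ is birationally a projective bundle, because $m$ general points of a general member impose independent conditions on $\Lambda$. By Lemma \ref{lem:HC}, $r(S_m)\to A_m$ is bijective. The map $S_m\to\Pic^0_{\mc C/U}$, $D\mapsto D-mo$, is also birationally a projective bundle, because $m$ is at least the genus and $\mc C\to U$ has a section. Both maps are compatible with adding $o$, and the claim follows.

Now let $Z$ and $Z'$ be rationally equivalent effective cycles of degree $4$. The rational functions that give the equivalence define a rational curve in a symmetric power of $X$, joining effective cycles $D_1$ and $D$ with $Z-Z'=D_1-D$. Thus $Z+D=Z'+D_1$ is $R$-equivalent to $Z'+D$.

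Choose a smooth geometrically irreducible curve on $X$ through $o$ and the support of $D$. For large $m$, the divisor $mo$ is linearly equivalent on this curve to $D+D'$ with $D'$ effective. Hence $Z+mo$ and $Z'+mo$ are $R$-equivalent. By the claim we may cancel $mo$.
\end{proof}

\section{Four double points on a cubic surface}

Let $X$ be a smooth cubic surface over a field $K$ of characteristic $0$.

\begin{constr}\label{constr}
For a point $z$ of $X$, define $V_z$ by the exact sequence
\begin{equation}\label{eq:V}
0\to V_z\to H^0(I_z(1))\otimes\OO_X(2)\to I_z(3)\to0.
\end{equation}
This is a vector bundle of rank $2$, with $c_1=3H$, $c_2=8$ and $h^0(V_z)=30-18=12$. If $L_1,L_2,L_3$ are linear forms defining $z$, a section of $V_z$ is a triple of quadrics $Q_i$ such that $\sum L_iQ_i$ vanishes on $X$. The spaces $\PP H^0(V_z)$ form a $\PP^{11}$-bundle over $X$.

We call a section $s$ of $V_z$ \emph{doubled} if its zero scheme $\Gamma$ consists, geometrically, of four points of length $2$, and the reduced scheme $Z=\Gamma_{\mathrm{red}}$ spans $\PP^3$.

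For any reduced $Z\subset X$ of degree $4$ that spans $\PP^3$, let $N_Z$ be the space of linear forms on $H^0(\OO_X(2)/I_Z^2(2))$ that vanish on the image of $H^0(\OO_X(2))$. These two spaces have dimensions $12$ and $10$, so
\[
\dim N_Z=2+h^0(I_Z^2(2)).
\]
Let $P$ be the scheme of pairs $(Z,[\phi])$ with $0\neq\phi\in N_Z$. Let $P^\circ\subset P$ be the open subset where $h^0(I_Z^2(2))=0$.

A doubled section gives an extension
\begin{equation}\label{eq:koszul}
0\to\OO_X\xrightarrow{\ s\ }V_z\to I_\Gamma(3)\to0.
\end{equation}
By Serre duality its class $\phi$ lies in $H^1(I_\Gamma(2))^*$, which is a subspace of $H^1(I_Z^2(2))^*=N_Z$. We put $\iota(z,[s])=(Z,[\phi])$. This makes sense over every extension of $K$. So $\iota$ defines a rational map on every subvariety of the $\PP^{11}$-bundle whose generic point is doubled.
\end{constr}

\begin{lem}\label{lem:dim}
The complement of $P^\circ$ in $P$ has dimension at most $8$. In particular $P^\circ$ is nonempty, and it is birational over $K$ to $\Sym^4X\times\PP^1$.
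\end{lem}

\begin{proof}
We may assume that $K$ is algebraically closed for the first assertion. Consider the pairs $(Z,D)$, where $Z$ is as above and $D\in|2H|$ is singular at the four points of $Z$. Over a given $Z$ with $h^0(I_Z^2(2))>0$, the space of $[\phi]$ has dimension two more than the space of $D$. So it suffices to show that the pairs $(Z,D)$ form a family of dimension at most $6$.

If $D$ is reduced, it determines $Z$ up to finitely many choices. A first order deformation of $(Z,D)$ changes the equation of $D$ by a quadric that vanishes on $Z$. The four points impose independent conditions on quadrics, so these pairs have dimension at most $9-4=5$.

Suppose that $D\geq2D_1$ for an irreducible curve $D_1$. If $\deg D_1=3$, then $D_1$ is a plane section and $D=2D_1$, which is impossible as $Z$ spans $\PP^3$. If $D_1$ is a conic with residual line $\Sigma$, then $D=2D_1+2\Sigma$. So in every case $D$ contains a double line $2\Sigma$. There are finitely many lines, and $\dim|2H-2\Sigma|=2$. As $Z\subset D$, these pairs have dimension at most $2+4=6$.

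Finally $\dim P\geq9$, so $P^\circ$ is nonempty. It is the projectivization of a rank $2$ bundle over an open subset of $\Sym^4X$.
\end{proof}

\begin{lem}\label{lem:inj}
The map $\iota$ is injective on geometric points.
\end{lem}

\begin{proof}
Since the middle term of \eqref{eq:koszul} is locally free, the linear form $\phi$ does not factor through any proper subscheme of $\Gamma$. This is the Cayley--Bacharach condition. Thus $\Gamma$ is the smallest subscheme through which $\phi$ factors. So $(Z,[\phi])$ determines $\Gamma$ and the extension \eqref{eq:koszul}, and hence the pair $(V_z,[s])$ up to isomorphism.

We have $\Ext^1(I_z(3),\OO_X(2))=H^1(I_z)^*=0$. By \eqref{eq:V}, it follows that $\Hom(V_z,\OO_X(2))=H^0(I_z(1))^*$. An isomorphism $V_z\to V_{z'}$ therefore extends to an isomorphism of the sequences \eqref{eq:V}. This forces $z=z'$. The isomorphism acts on $I_z(3)$ by a scalar, hence by the same scalar on $H^0(I_z(1))$ and on $V_z$.
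\end{proof}

\section{A vector bundle on a K3 surface}\label{sec:K3}

In this section the ground field is algebraically closed of characteristic $0$. Let $p_1,\dots,p_6\in\PP^2$ be six points, no three on a line and not all on a conic, and fix vectors representing them. Let $\Pi$ be the dual plane, whose points are the classes $[g]$ of linear forms. Let $\Pi_i\subset\Pi$ be the line $g(p_i)=0$. Put $\mc F=T_\Pi(-1)$. The fiber of $\Sym^d\mc F$ at $[g]$ is the space of forms of degree $d$ on the line $g=0$.

We use the following coordinates near a general point of $\Pi_i$. Choose affine coordinates $(u,v)$ on $\PP^2$ centered at $p_i$, and write a line as $v=au+t$. Then $(a,t)$ are coordinates on $\Pi$, the line $\Pi_i$ is $t=0$, and $\Sym^d\mc F$ has the basis $1,u,\dots,u^d$. For $j\leq d$, define the local subsheaf
\[
\mc L^d_j=\langle t^j,\ t^{j-1}u,\ \dots,\ u^j,\ u^{j+1},\ \dots,\ u^d\rangle\subset\Sym^d\mc F.
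\]
It expresses the condition of having multiplicity at least $j$ at $p_i$.

\begin{constr}
Let $S\subset\PP^5$ be the surface of points $[\tau_1:\dots:\tau_6]$ such that $\tau_i^2=g(p_i)$ for some linear form $g$. It is an intersection of three quadrics. It is smooth because no three of the $\Pi_i$ meet, so it is a K3 surface. The map $\kappa:S\to\Pi$ is a Galois cover of degree $32$, with $\kappa^*\OO_\Pi(1)=\OO_S(2)$. Let $D_i\subset S$ be the curve $\tau_i=0$, with local equation $\tau$. Then $t=\tau^2$ up to a unit.

Let
\[
\mc U\subset\kappa^*\Sym^4\mc F\otimes\OO_S(1)
\]
be the reflexive, hence locally free, subsheaf that equals the whole bundle outside $\bigcup D_i$, and that at the generic point of each $D_i$ is
\begin{equation}\label{eq:U}
\langle\tau^3,\ \tau u,\ u^2,\ u^3,\ u^4\rangle=\kappa^*\mc L^4_2+\tau\,\kappa^*\mc L^4_1.
\end{equation}
Here we trivialize $\OO_S(1)$ locally. The subsheaf $\mc U$ is preserved by all sign changes of the $\tau_i$.
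\end{constr}

Degrees and slopes on $S$ are taken with respect to $\OO_S(1)$.

\begin{prop}\label{prop:slope}
The minimal slope $\mu=\mu_{\min}(\mc U)$ is positive.
\end{prop}

\begin{proof}
Let $\mc Q$ be the last quotient in the Harder--Narasimhan filtration of $\mc U$, and let $r\geq1$ be its rank. The kernel of $\mc U\to\mc Q$ is Galois invariant. By descent there is a torsion free quotient $\mc G$ of $\Sym^4\mc F$ such that $\mc Q$ is the image of $\mc U$ in $\kappa^*\mc G\otimes\OO_S(1)$ modulo torsion.

Let $\Lambda\subset\Pi$ be a general line, that is, the pencil of lines through a general point of $\PP^2$. For $I\subset\{1,\dots,6\}$, let $\mc E_I\subset\Sym^4\mc F|_\Lambda$ be the subsheaf given at the point $\Lambda\cap\Pi_i$ by $\mc L^4_1$ if $i\in I$, and by $\mc L^4_2$ if $i\notin I$. It has rank $5$ and degree
\[
10-|I|-3(6-|I|)=2|I|-8.
\]
Let $\mc G_I$ be its image in $\mc G|_\Lambda$.

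We have $t\mc L^4_1\subset\mc L^4_2\subset\mc L^4_1$. So at $\Lambda\cap\Pi_i$ the images of $\mc L^4_1$ and $\mc L^4_2$ in $\mc G|_\Lambda$ have bases of the form
\[
e_1,\dots,e_r\qquad\text{and}\qquad te_1,\dots,te_m,e_{m+1},\dots,e_r.
\]
By \eqref{eq:U}, the image of $\mc U$ has the basis $\tau e_1,\dots,\tau e_m,e_{m+1},\dots,e_r$, whose determinant is halfway between the other two. Taking into account the twist by $\OO_S(1)$, we get for every $I$, with complement $I^c$,
\begin{equation}\label{eq:deg}
\frac1{32}\deg\mc Q|_{\kappa^{-1}(\Lambda)}=\frac12\left(r+\deg\mc G_I+\deg\mc G_{I^c}\right).
\end{equation}

The bundle $\Sym^4\mc F|_\Lambda$ is the direct image of $\OO_{\PP^2}(4)$ from the blow-up of $\PP^2$ at the base point of $\Lambda$. Hence $H^0(\mc E_I)$ is the space of plane quartics that pass through all the $p_i$ and are singular at $p_i$ for $i\notin I$. Likewise $H^0(\mc E_I(-1))$ is the space of plane cubics satisfying the same conditions.

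Suppose that $|I|=4$. Such a cubic would contain the line through the two singular points, and the residual conic would pass through all six points. So $H^0(\mc E_I(-1))=0$. As $\deg\mc E_I=0$, the bundle $\mc E_I$ is trivial, and
\begin{equation}\label{eq:four}
\deg\mc G_I\geq0\qquad\text{if }|I|=4.
\end{equation}

Suppose that $I=\{i,j\}$. Let $c_1,\dots,c_6$ be the basis of the space of conics with $c_i(p_j)=\delta_{ij}$. A quartic singular at the four points outside $I$ is a quadratic form in $c_i$ and $c_j$. So $H^0(\mc E_I)$ is spanned by $c_ic_j$. As $\deg\mc E_I=-4$, we get $\mc E_I\cong\OO\oplus\OO(-1)^{\oplus4}$. All summands of $\mc G_I$ then have degree at least $-1$, and
\begin{equation}\label{eq:two}
\deg\mc G_I\geq1-r\qquad\text{if the image of $c_ic_j$ in $\mc G$ is nonzero.}
\end{equation}

It remains to see that such a pair $i\neq j$ exists. We show that the products $c_ic_j$ with $i\neq j$ span the fiber of $\Sym^4\mc F$ at any $[g]\notin\bigcup\Pi_i$. Let $\chi$ be a linear form on plane quartics that kills these products and all multiples of $g$. Quartics are spanned by products of conics, so $\chi(h)=\sum_i\chi(c_i^2)h(p_i)$ for every quartic $h$. Taking $h=g^2c_i$ gives $\chi(c_i^2)=0$. Thus $\chi=0$.

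By \eqref{eq:four} and \eqref{eq:two}, the right side of \eqref{eq:deg} is at least $1/2$.
\end{proof}

Let $\pi:\UU\to S$ be the total space of $\mc U$. A tensor on $\UU$ has \emph{weight} $e$ if its pull-back under scalar multiplication by $\lambda$ on the fibers is $\lambda^e$ times itself.

\begin{lem}\label{lem:vanish}
Let $L$ be a line bundle on $S$. If $\Omega_\UU^{\otimes N}\otimes\pi^*L$ has a nonzero section of weight $e$, then $e\mu\leq\deg L$.
\end{lem}

\begin{proof}
The sequence $0\to\pi^*\Omega_S\to\Omega_\UU\to\pi^*\mc U^*\to0$ is equivariant, and local sections of $\mc U^*$ have weight $1$. Using the induced filtration of $\Omega_\UU^{\otimes N}$, we obtain for some $i\leq e$ a nonzero section of
\[
\Omega_S^{\otimes(N-i)}\otimes(\mc U^*)^{\otimes i}\otimes\Sym^{e-i}\mc U^*\otimes L.
\]
The cotangent bundle of a K3 surface is semistable of slope $0$ \cite[Section 9.4]{Huy}. In characteristic $0$ tensor products of semistable sheaves are semistable \cite[Theorem 3.1.4]{HL}, so $\mu_{\max}$ is additive. The displayed bundle therefore has maximal slope at most $\deg L-e\mu$, and this number must be nonnegative.
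\end{proof}

\section{Proof of Theorem \ref{thm:fibers}}

Most of this section is devoted to the following statement.

\begin{prop}\label{prop:key}
Let $X$ be a smooth cubic surface over an algebraically closed field $k$ of characteristic $0$. Let $F$ be an extension of $k$, and let $z\in X(F)$ be a point on none of the $27$ lines. Then $\PP H^0(V_z)$ contains a rationally connected $F$-subvariety $W$ of dimension $7$ whose generic point is a doubled section.
\end{prop}

Write $X$ as the blow-up of $\PP^2$ at $p_1,\dots,p_6$, with exceptional curves $E_i$, and let $\ell$ be the pull-back of the class of a line. We use the notation of Section \ref{sec:K3} for these six points, so that $\Pi=|\ell|$. All objects are extended to $F$. Put
\[
\ell'=2H-\ell=5\ell-2\textstyle\sum E_i,\qquad M=3H-\ell=8\ell-3\textstyle\sum E_i.
\]
The system $|\ell'|$ gives another blow-down to $\PP^2$. The system $|M|=|H+\ell'|$ is base point free, with $h^0(M)=9$.

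The class $M-\ell=7\ell-3\sum E_i$ has Euler characteristic $0$. It has no sections, since $(M-\ell)\cdot\ell'=-1$, and it has no $H^2$. So all its cohomology vanishes, and
\begin{equation}\label{eq:restrict}
H^0(X,M)\xrightarrow{\ \sim\ }H^0(C,M|_C)\qquad\text{for every }C\in|\ell|.
\end{equation}

\begin{lem}
There is an exact sequence $0\to\OO_X(\ell)\to V_z\to\OO_X(M)\to0$.
\end{lem}

\begin{proof}
By \eqref{eq:V}, $H^0(V_z(-\ell))$ is the kernel of a map $H^0(\ell')^{\oplus3}\to H^0(I_z(M))$ between spaces of dimensions $9$ and $8$. Let $(t_1,t_2,t_3)$ be a nonzero element, so that $\sum L_it_i=0$.

Suppose that the $t_i$ are linearly dependent. After a change of basis, $t_3=0$ and $L_1t_1=-L_2t_2\neq0$. The plane sections $L_1=0$ and $L_2=0$ have no common component, since $z$ is on no line. So $L_1$ divides $t_2$, and $\ell'-H$ is effective. This is impossible, because it is a nonzero class of degree $0$.

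Thus the $t_i$ form a basis of $H^0(\ell')$ and have no common zero. They define a subbundle $\OO_X(\ell)\subset V_z$, with quotient $\OO_X(3H-\ell)$.
\end{proof}

\subsection*{A degeneration}
Since $H^1(\ell)=0$, we can choose a linear section $f\mapsto\tilde f$ of the map $H^0(V_z)\to H^0(M)$. We identify $\PP H^0(V_z)$ with the space $\PP^{11}$ of points $[g:f]$, where $g\in H^0(\ell)$ and $f\in H^0(M)$.

In a local splitting $V_z=\OO_X(\ell)\oplus\OO_X(M)$, write $\tilde f=(f',f)$. To a point $([g:f],\epsilon)$ of $\PP^{11}\times\Aff^1$ we attach the subscheme
\[
\Gamma=\{g+\epsilon f'=f=0\}\subset X.
\]
It does not depend on the splitting, because a change of splitting alters $f'$ by a multiple of $f$. For $\epsilon\neq0$ it is the zero scheme of $g+\epsilon\tilde f$. For $\epsilon=0$ it is $\{g=f=0\}$. It is unchanged under the action of $\Gm$ given by
\[
\lambda\cdot([g:f],\epsilon)=([g:\lambda f],\lambda^{-1}\epsilon).
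\]

Let $\mc B\subset\PP^{11}\times\Aff^1$ be the open set where $g\neq0$ and $\Gamma$ is finite and curvilinear. Over $\mc B$ the schemes $\Gamma$ form a finite flat family of degree $8$. Let $\mc H$ be the $\mc B$-scheme that parametrizes the subschemes $Z\subset\Gamma$ of degree $4$ whose ideal in $\OO_\Gamma$ has square zero.

Locally on $\mc B$ we can write $\OO_\Gamma=\OO_{\mc B}[\xi]/(\alpha)$ with $\alpha$ monic of degree $8$. Then $Z$ is given by a monic polynomial $\beta$ of degree $4$ with $\beta^2=\alpha$. Squaring of monic polynomials is a closed immersion $\Aff^4\to\Aff^8$. So $\mc H$ is a closed $\Gm$-stable subscheme of $\mc B$, locally the preimage of this smooth subvariety of codimension $4$. Its geometric points are those at which $\Gamma$ has even length everywhere. We use a subscript $0$ for fibers over $\epsilon=0$.

\begin{lem}\label{lem:smooth}
Let $b=([g:f],0)$ be a geometric point of $\mc H_0$, and let $C\subset X$ be the curve $g=0$. Assume one of the following.
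\begin{enumerate}
\item The curve $C$ is smooth.
\item The curve $C$ has a single node $x$, and $\Gamma$ consists of four points of length $2$, one of which is supported at $x$.
\end{enumerate}
Then $\mc H\to\Aff^1$ is smooth of relative dimension $7$ at $b$.
\end{lem}

\begin{proof}
The normal space to the variety of squares at $\beta^2$ is $\OO_Z$, the space of polynomials modulo $\beta$. We must show that the map $T_b\mc B_0\to\OO_Z$ is surjective. It sends a first order deformation of $\Gamma$ to its class in $T^1_\Gamma\otimes\OO_Z$, so it can be computed separately at each point of $\Gamma$.

At a smooth point of $C$, a variation $(0,\dot f)$ of $(g,f)$ is sent to $\dot f|_Z$, up to a unit. At the node, the curve $f=0$ is smooth and $g$ is singular, so a variation $(\dot g,\dot f)$ is sent to $\dot g(x)$, up to a unit. The map $H^0(X,M)\to H^0(\Gamma,M|_\Gamma)$ is surjective, by \eqref{eq:restrict} and because $H^1(C,\OO_C)=0$. Moreover there is a $\dot g$ with $\dot g(x)\neq0$. The lemma follows.
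\end{proof}

\subsection*{The special fiber}
Outside $\bigcup\pi^{-1}(D_i)$, a point of $\UU$ is represented by a vector $(\tau_1,\dots,\tau_6)$ and a quartic form $\sigma$ on the corresponding line $g=0$, up to simultaneous scaling. This line misses the $p_i$. By \eqref{eq:restrict} there is a unique octic $f\in H^0(M)$ whose restriction to the line is $\sigma^2$. The point $[g:f]$ is well defined, and we obtain a rational map
\[
\psi:\UU\dashrightarrow\mc H_0.
\]
It is generically finite onto its image. Scaling by $\lambda$ on $\UU$ corresponds to the action of $\lambda^2$ on $\mc H_0$.

\begin{lem}\label{lem:psi}
There is an open set $\UU^\circ\subset\UU$, with complement of codimension at least $2$, on which $\psi$ is a morphism to the smooth locus of $\mc H\to\Aff^1$.
\end{lem}

\begin{proof}
Outside $\bigcup\pi^{-1}(D_i)$ and the zero section, we are in case (1) of Lemma \ref{lem:smooth}. So it suffices to consider a general point of $\pi^{-1}(D_i)$. There $C=E_i+C'$, where $C'$ is the strict transform of a line through $p_i$ and no other $p_j$.

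The sections of $M$ are the octics with triple points at all the $p_j$. The substitution $v=au+t$ therefore gives a map
\begin{equation}\label{eq:lattice}
H^0(M)\otimes\OO_\Pi\to\mc L^8_3
\end{equation}
of locally free sheaves of rank $9$ near a general point of $\Pi_i$. At $t=0$, the coefficients of $t^3,t^2u,tu^2,u^3$ give the cubic term of $f$ at $p_i$, which is the section $f|_{E_i}$. The coefficients of $u^3,\dots,u^8$ give $f|_{C'}$, after division by $u^3$. By \eqref{eq:restrict} the map \eqref{eq:lattice} is injective on this fiber, so it is an isomorphism there.

After an \'etale base change we may assume that $t=\tau^2$. In terms of the fiber coordinates $b_0,\dots,b_4$ of $\UU$, we have
\[
\sigma=b_0\tau^3+b_1\tau u+b_2u^2+b_3u^3+b_4u^4.
\]
Expanding the square, we find that $\sigma^2\in\kappa^*\mc L^8_3$, and that
\[
\sigma^2\equiv t(b_0t+b_1u)^2+u^4(b_2+b_3u+b_4u^2)^2\pmod{\tau\,\kappa^*\mc L^8_3}.
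\]
Hence $f$ extends regularly across $\tau=0$, and there
\[
f|_{E_i}=t(b_0t+b_1u)^2,\qquad f|_{C'}=u(b_2+b_3u+b_4u^2)^2.
\]
Here $[t:u]$ are homogeneous coordinates on $E_i$. For general $b_j$, both restrictions have a simple zero at the node of $C$, so $\Gamma$ has length $2$ at the node. There is one more double point on $E_i$, and there are two more on $C'$. This is case (2) of Lemma \ref{lem:smooth}.
\end{proof}

Let $\mc Y_0$ be the connected component that contains $\psi(\UU^\circ)$ in the special fiber of the smooth locus of $\mc H\to\Aff^1$. Remove the other components of this special fiber from the smooth locus, and let $\mc Y$ be the connected component of the result that contains $\mc Y_0$. Both $\mc Y$ and $\mc Y_0$ are smooth and connected, and both receive a morphism from the geometrically irreducible variety $\UU^\circ$. So they are geometrically irreducible. They are stable under $\Gm$.

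Both $\UU$ and $\mc Y_0$ have dimension $7$, so $\psi$ dominates $\mc Y_0$. A general point of $\mc Y_0$ is thus given by a line, a divisor of degree $4$ on it, and a scalar. In other words, $\mc Y_0$ is birational to a $\Gm$-bundle over the projective bundle $\PP(\Sym^4\mc F)$ on $\Pi$. In particular $\mc Y_0$ is rational.

Let $W\subset\PP H^0(V_z)$ be the fiber of $\mc Y$ over $\epsilon=1$. The action gives an isomorphism $\mc Y\setminus\mc Y_0\cong W\times\Gm$. So $W$ is geometrically integral of dimension $7$. At a general point of $\mc Y_0$, the scheme $Z$ consists of four distinct points on a twisted cubic, and these span $\PP^3$. This is an open condition on $\mc Y$, so the generic point of $W$ is a doubled section.

\begin{proof}[Proof of Proposition \ref{prop:key}]
It remains to show that $W$ is rationally connected, and for this we may assume that $F$ is algebraically closed. Suppose that it is not. Its maximal rationally connected fibration is then a dominant rational map $W\dashrightarrow T$, with $T$ smooth and projective of dimension $r\geq1$. The variety $T$ is not uniruled \cite[Corollary 1.4]{GHS}, so $K_T$ is pseudoeffective \cite[Corollary 0.3]{BDPP}.

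Let $\rho:\mc Y\dashrightarrow T$ be the induced $\Gm$-invariant map. It is defined outside a subset of codimension $2$. Let $T_0$ be the closure of $\rho(\mc Y_0)$. It is unirational, so $T_0\neq T$. Choose an effective ample divisor $A$ on $T$ that does not contain $T_0$. Then $\mc A=\rho^*A$ is an effective $\Gm$-invariant divisor on $\mc Y$ that does not contain $\mc Y_0$.

The closure of $\psi^*(\mc A|_{\mc Y_0})$ is an effective divisor on $\UU$ that is invariant under scaling. So it is the divisor of a section $h$ of $\pi^*L$, of some weight $d\geq0$, for some line bundle $L$ on $S$. Fix an integer $n\geq1$ with
\begin{equation}\label{eq:n}
2n\mu>\deg L,
\end{equation}
which is possible by Proposition \ref{prop:slope}.

The divisor $nK_T+A$ is big. So for some $q\geq1$ there is a nonzero rational section $\omega$ of $K_T^{\otimes qn}$ with poles bounded by $qA$. Put $N=rqn$. Using the inclusion $K_T\subset\Omega_T^{\otimes r}$, we view $\rho^*\omega$ as a $\Gm$-invariant rational section of $\Omega_{\mc Y/\Aff^1}^{\otimes N}$, with poles bounded by $q\mc A$. It is nonzero, because the fibers over $\epsilon\neq0$ dominate $T$.

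At a general point of $T_0$, choose local coordinates $y_1,\dots,y_r$ on $T$ such that $y_1$ vanishes on $T_0$. There $\omega$ is a regular multiple of $(dy_1\wedge\dots\wedge dy_r)^{\otimes qn}$. Near the generic point of $\mc Y_0$, the function $\rho^*y_1$ is divisible by $\epsilon$, and hence so is its differential relative to $\Aff^1$. Therefore
\[
\rho^*\omega=\epsilon^w\omega'\qquad\text{with } w\geq qn,
\]
where $\omega_0=\omega'|_{\mc Y_0}$ is a nonzero rational section of $\Omega_{\mc Y_0}^{\otimes N}$ with poles bounded by $q\mc A|_{\mc Y_0}$. Since $\rho^*\omega$ is invariant and $\lambda^*\epsilon=\lambda^{-1}\epsilon$, we have $\lambda^*\omega_0=\lambda^w\omega_0$.

Now $h^q\,\psi^*\omega_0$ is a nonzero regular section of $\Omega_\UU^{\otimes N}\otimes\pi^*L^{\otimes q}$ on $\UU^\circ$. By Lemma \ref{lem:psi} it extends to $\UU$. Its weight is $qd+2w\geq2qn$. Lemma \ref{lem:vanish} gives $2qn\mu\leq q\deg L$, which contradicts \eqref{eq:n}.
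\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibers}]
Let $k$ be an algebraic closure of $K$. Apply Proposition \ref{prop:key} with $F=k(X)$ and with $z$ the generic point. The closure $J$ of $W$ in the $\PP^{11}$-bundle over $X_k$ is irreducible of dimension $9$. It dominates $X_k$ with rationally connected generic fiber.

By Lemmas \ref{lem:dim} and \ref{lem:inj}, $\iota$ maps $J$ birationally onto $P^\circ_k$. The same is true of every Galois conjugate of $J$. As $\iota$ is injective, these conjugates all coincide. So $J$ is defined over $K$, and $\iota:J\dashrightarrow P^\circ$ is a birational map over $K$. By Lemma \ref{lem:dim}, we may take for $\Phi$ the inverse of $\iota$ followed by the projection $J\to X$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:rc}}

We use two further results.
\begin{itemize}
\item If $X$ is a smooth projective geometrically rational surface over a perfect field of cohomological dimension at most $1$, then the degree map on $CH_0(X)$ is injective \cite[Theorem A]{CT83}.
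\item In characteristic $0$, let $Y\to X$ be a dominant proper morphism of varieties, with $X$ smooth and with rationally connected generic fiber. Then the fiber over any point $x$ contains a closed rationally connected subvariety defined over the residue field of $x$ \cite[Theorem 1.2]{HX}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:rc}]
The hypersurface $X$ is rationally connected, so it has a $K$-point. Given two points, either the line joining them lies in $X$, or a general $\PP^3$ containing this line cuts out a smooth cubic surface. So we may assume that $X$ is a surface.

Property (RC), applied to Weil restrictions of Severi--Brauer varieties, shows that all finite extensions of $K$ have trivial Brauer group. Hence $K$ has cohomological dimension at most $1$, and any two zero-cycles of degree $4$ on $X$ are rationally equivalent. By Proposition \ref{prop:sym4} and Lemma \ref{lem:HC}, $\Hilb^4X$ has a single $R$-equivalence class.

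Let $Y$ be a smooth projective model of $\Hilb^4X\times\PP^1$ on which $\Phi$ is a morphism. Then $Y(K)/R$ is a single point. By Theorem \ref{thm:fibers} and \cite{HX}, the fiber of $Y$ over any $x\in X(K)$ contains a closed rationally connected $K$-subvariety. A resolution of this subvariety has a $K$-point. Thus $Y(K)\to X(K)$ is surjective, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rsc}]
By adjoining function fields of rationally connected varieties transfinitely often, we obtain an extension $K'$ of $K$ with property (RC). A fibration with rationally connected base and generic fiber has rationally connected total space \cite[Corollary 1.3]{GHS}. So $K'$ is a directed union of function fields of rationally connected $K$-varieties. By Theorem \ref{thm:rc}, a chain of rational curves joins $x$ and $y$ over $K'$, and it is defined over one of these subfields.
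\end{proof}

The specialization of $R$-equivalence is well known, see \cite{KollarSpec}. We need it for valuations of arbitrary rank, so we recall the Newton polygon argument; compare \cite[Section 3]{STZ}.

\begin{lem}\label{lem:spec}
Let $O$ be a valuation ring with fraction field $F$ and residue field $K$, and let $\mc X\subset\PP^n_O$ be a closed subscheme. Then $R$-equivalent points of $\mc X(F)$ have $R$-equivalent reductions in $\mc X(K)$.
\end{lem}

\begin{proof}
By a totally ramified extension of $F$ we may make the value group divisible without changing $K$. A morphism $\PP^1_F\to\mc X_F$ is given by a polynomial $\sum_{i=0}^da_is^i$, with $a_i\in F^{n+1}$ and $a_0,a_d\neq0$. Let $v(a_i)$ be the least valuation of a coordinate of $a_i$.

Let $i<j$ index consecutive vertices of the lower convex hull of the points $(l,v(a_l))$. There are $b,c\in F^*$ such that $b\sum_la_l(cs)^l$ has coefficients in $O$, and its reduction has lowest term in degree $i$ and highest term in degree $j$. This reduction defines a morphism $\PP^1_K\to\mc X_K$ joining the reductions of $[a_i]$ and $[a_j]$. Together these curves join the reductions of $[a_0]$ and $[a_d]$.
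\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The field $K$ is $C_1$ by the theorems of Tsen and Lang, so $X(K)\neq\emptyset$. Let $x\neq y$ be two rational points. Intersecting with a $\PP^3$ through them, we may assume that $X$ is a cubic surface, possibly singular, and that $x$ and $y$ are coordinate points. (If the $\PP^3$ lies in $X$, there is nothing to prove.)

Suppose first that $K$ is the residue field of a nontrivial valuation on a field $F$ with property (RC). The lifts of the equation of $X$ that vanish at the two coordinate points are Zariski dense among all cubic forms over $F$ that vanish there. So one of them defines a smooth surface. By Theorem \ref{thm:rc} and Lemma \ref{lem:spec}, $x$ and $y$ are $R$-equivalent.

Choose an algebraically closed field $L$ of characteristic $0$, with a nontrivial valuation whose residue field is $k$. The Gauss valuation on $L(t)$ has residue field $k(t)$. The function field $K$ of a curve over $k$ is a finite separable extension of $k(t)$, for a suitable $t$. Lifting the minimal polynomial of a generator, we obtain a finite extension $F$ of $L(t)$ with residue field $K$. The field $F$ has property (RC) by \cite{GHS}. This proves the theorem for function fields.

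Now let $K=k\Lau{t}$. Take ultrapowers with respect to a nonprincipal ultrafilter on $\mathbb N$, and let $F$, $O$ and $k'$ be the ultrapowers of $L(t)$, $k[t]_{(t)}$ and $k$. The field $F$ has property (RC). Indeed, a smooth projective rationally connected $F$-variety spreads out to a family of such varieties over a finitely generated $\mathbb Q$-algebra, so it is an ultraproduct of such varieties over $L(t)$.

The Gauss valuation induces a valuation on $F$ whose residue field is the fraction field of $O$. The ring $O$ is itself a valuation ring, and the natural map $O\to\varprojlim O/t^nO=k'[[t]]$ is surjective. By composing valuations, we see that $k'\Lau{t}$ is a residue field of $F$. Hence $x$ and $y$ are joined by a chain of rational curves over $k'\Lau{t}$.

This chain is a $k'\Lau{t}$-point of an affine $K$-scheme of finite type that parametrizes chains from $x$ to $y$. After rescaling the coordinates by powers of $t$, it becomes a solution in $k'[[t]]$ of a system of polynomial equations over $k[[t]]$. By the Nullstellensatz, the system has a solution in $k[t]/(t^n)$ for every $n$. By Greenberg's theorem \cite{Greenberg}, it has a solution in $k[[t]]$. So $x$ and $y$ are $R$-equivalent over $K$.
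\end{proof}

\end{document}
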